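\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\def\eps{\varepsilon}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\cN{\mathcal N}\def\cZ{\mathcal Z}\def\cV{\mathcal V}\def\cK{\mathcal K}
\def\fM{\mathfrak M}\def\fm{\mathfrak m}
\def\SL{\mathrm{SL}}
\def\d{\,{\rm d}}
\DeclareMathOperator{\hgt}{ht}
\newcommand\1{\mathds{1}}

\title[The determinant equation in an arbitrary norm]{Counting solutions to the determinant equation in an arbitrary norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be sufficiently large and let $\|\cdot\|$ be any norm on the real $n\times n$ matrices. We prove an asymptotic formula for the number of $M\in\SL_n(\Z)$ with $\|M\|\leq N$, with main term of order $N^{n^2-n}$ and error term $O_\eps(N^{n^2-n-1+\eps})$. This exponent is best possible. For a general norm, earlier methods saved only a factor $N^{O(1/n)}$. We fibre the problem into quadratic determinant equations, and we combine Kloosterman sums with the geometry of numbers to control all Fourier coefficients of $\SL_n(\Z)$ on almost all boxes of side $N^{1/2}$.
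\end{abstract}

\maketitle

\section{Introduction}

By an argument of Gauss, the number of integer points in a Euclidean convex body dilated by $N$ equals its volume up to a relative error $O(1/N)$, whatever the shape of the body. It is natural to ask whether the same holds for the integer points on a determinant hypersurface. Given a norm $\|\cdot\|$ on $\R^{n\times n}$, a non-zero integer $h$ and a real number $N\geq1$, put
\[ T_n(h,N)=|\{M\in\Z^{n\times n}:\det M=h\ \text{and}\ \|M\|\leq N\}|. \]
When $n=2$ and the norm is Euclidean, Selberg proved that $T_2(1,N)=6N^2+O(N^{4/3})$, and the expected error term is $O_\eps(N^{1+\eps})$, see \cite[Chapter 12]{Iw}. For the supremum norm and fixed $h$, this expected bound was obtained in \cite{CM1,DHP}, following work of Afifurrahman \cite{Af}. Chapman and Mudgal \cite{CM2} proved it for $h=N^2+O(N)$, and obtained the error term $O_\eps(N^{3/2+\eps})$ for all $h$. Each of these arguments depends on the particular shape of the unit ball.

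In this paper we show that, in large dimension, the shape is irrelevant. We define the real density
\[ \sigma_\infty=\lim_{\eta\to0^+}(2\eta)^{-1}\int_{\|x\|\leq1}\1_{|\det x|<\eta}\d x, \]
which is positive and finite. Our main result is the following.

\begin{theorem}\label{thm1.1}
There is an absolute constant $n_0$ such that, for every $n\geq n_0$ and every norm on $\R^{n\times n}$, we have
\[ T_n(1,N)=\frac{\sigma_\infty}{\zeta(2)\cdots\zeta(n)}N^{n^2-n}+O_{\eps,\|\cdot\|}(N^{n^2-n-1+\eps}). \]
\end{theorem}

The exponent $n^2-n-1$ cannot be lowered. Indeed, for the supremum norm the left-hand side is constant between consecutive integers, while the main term changes by $\gg N^{n^2-n-1}$. No smoothness, curvature or invariance is required of the norm. Thus the theorem covers all entrywise $\ell^p$ norms, operator norms and polyhedral norms, as well as their translates $\|z^{-1}Mz'\|$. This freedom also allows us to change the determinant.

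\begin{corollary}\label{cor1.2}
For every $n\geq n_0$, every norm and every integer $h\neq0$, we have
\[ T_n(h,N)=\sigma_\infty\mathfrak S_hN^{n^2-n}+O_{\eps,h,\|\cdot\|}(N^{n^2-n-1+\eps}), \]
where
\[ \mathfrak S_h=\frac{|h|^{1-n}}{\zeta(2)\cdots\zeta(n)}\sum_{d_1\cdots d_n=|h|}d_2d_3^2\cdots d_n^{n-1}. \]
\end{corollary}

To compare Theorem \ref{thm1.1} with earlier work, write the error term as $O_\eps(N^{n^2-n-\delta+\eps})$. For the Euclidean norm, Duke--Rudnick--Sarnak \cite{DRS} obtained $\delta=1/(n+1)$, and Gorodnik--Nevo--Yehoshua \cite{GNY} roughly doubled this. Blomer--Lutsko \cite{BL} then obtained $\delta=1$ for $n=3$, $\delta=6/5$ for $n=4$, and $\delta=1+2^{-1/2}+O(1/n)$ in general. These results use spherical harmonic analysis, and so they need the ball to be invariant under $\mathrm{SO}(n)$ on both sides. For an arbitrary norm, power savings are due to Maucourant \cite{Mau} and Gorodnik--Nevo \cite{GN}. The method of \cite{GN} divides the exponent supplied by the spectral gap by $n^2$, which leaves $\delta=O(1/n)$. Theorem \ref{thm1.1} replaces this by the optimal value $\delta=1$.

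Our result has two limitations. The constant $n_0$ is effective but very large, and, unlike \cite{CM2}, we do not obtain uniformity in $h$. We note that the statement of Theorem \ref{thm1.1} for $n=2$ would contain the conjectured bound in Selberg's problem.

\subsection*{Proof ideas}
We will prove that the count changes by a relative amount $O(N^{-1+\eps})$ when the ball is moved by a bounded element of $\SL_n(\R)\times\SL_n(\R)$. We may then smooth the problem at a fixed scale and apply mixing as in \cite{EM}, with no loss depending on the dimension. The passage from almost invariance to equidistribution is in the spirit of \cite{EMV}.

On a typical box of side $N^{1/2}$, the boundary of the ball lies within about $1$ of a hyperplane. It therefore suffices to understand linear exponential sums over the unimodular matrices in such a box. The phase is dictated by the norm, so we need estimates which hold for all phases at once.

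Following Schmidt \cite{Sch} and Katznelson \cite{Ka}, we encode a set of columns by its orthogonal lattice. If all but two columns are fixed, the equation becomes $x_1x_4-x_2x_3=1$. We split the Fourier transform of its solution set into major and minor arcs, as is done for spheres in \cite{MSW}. On the major arcs, the zero frequency has the invariance that we want. The other frequencies are well separated, and convexity shows that they contribute a proportion $O(N^{-1+\eps})$.

Two columns do not supply enough solutions in a box to treat the minor arcs. Here we free $k$ columns $X$, where $k$ is a large constant. The equation becomes $\det(PX)=1$, where the rows of $P$ span the lattice orthogonal to the other columns. By positivity we may regard $P$ as a random linear map, and we bound the supremum over all phases by a high moment. A tuple of points occurring in this moment satisfies $j$ extra linear relations with probability about $N^{-jn/2}$, while a priori it could be too heavy by a factor $N^n$. For $j\leq2$ we remove this factor by bounding the additive energy of the matrices in $\SL_k(\Z)$ with some prescribed columns.

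\subsection*{Outline}
In \S\ref{sec2} we collect lemmas on lattices, and in \S\ref{sec3} we estimate exponential sums over the quadratic determinant equation. In \S\ref{sec4} we study the real density and approximate the ball by half-spaces. The major and minor arcs are treated in \S\ref{sec5} and \S\ref{sec6}. We deduce Theorem \ref{thm1.1} and Corollary \ref{cor1.2} in \S\ref{sec7}.

\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector or matrix, $e(x)=e^{2\pi ix}$ and $w(x)=e^{-\pi|x|^2}$. We put $\Gamma=\SL_n(\Z)$, $G=\SL_n(\R)$ and
\[ \Delta=n^2-n,\qquad r=132,\qquad k=13r^2. \]
The letter $C$ denotes a constant which may change from line to line but \emph{never depends on $n$}. We take $n$ large in terms of all such constants, then $\eps$ small, and then $N$ large. Implied constants may depend on $n$, on $\eps$, and on the constants in $\|\cdot\|\asymp|\cdot|$. We write $A\lesssim B$ for $A\ll N^{O(\eps)}B$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$; a negligible function of $M$ is also required to decay rapidly in $|M|/N$.

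\section{Preliminaries}\label{sec2}

For $f:\Z^d\to\mathbb C$, put $\hat f(\theta)=\sum_xf(x)e(\theta\cdot x)$. Given an even integer $p$, let $\sum^*$ denote a sum subject to $x_1+\dots+x_{p/2}=x_{p/2+1}+\dots+x_p$. Orthogonality and H\"older's inequality give
\begin{equation}\label{2.1}
\Big|\sideset{}{^*}\sum f_1(x_1)\cdots f_p(x_p)\Big|\leq\|\hat f_1\|_p\cdots\|\hat f_p\|_p,
\end{equation}
and the sum equals $\|\hat f\|_p^p$ if every $f_l$ is the same real function $f$. Hence, if a real function $f(x,y)=f_y(x)$ vanishes unless $y$ lies in a finite set $\mathcal Y$, then
\begin{equation}\label{2.2}
\|\hat f\|_p^p\leq|\mathcal Y|^{p-1}\max_y\|\hat f_y\|_p^p.
\end{equation}

We use the following facts from \cite{Ca}. A lattice $\Lambda$ of rank $d$ with successive minima $\lambda_1\leq\dots\leq\lambda_d$ has $\det\Lambda\asymp\lambda_1\cdots\lambda_d$, and has a \emph{reduced} basis, for which $|\sum x_ib_i|\asymp\sum|x_i|\lambda_i$. The minima of the dual lattice $\Lambda^*$ are $\asymp1/\lambda_i$. A ball of radius $H$ contains $O(\prod(1+H/\lambda_i))$ points of $\Lambda$, and this is $O(H^d/\det\Lambda)$ if $\lambda_d\ll H$.

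\begin{lemma}\label{lem2.1}
A lattice $\Lambda$ of rank $d$ has $O((H^d/\det\Lambda)^{d-1+\eps})$ bases consisting of vectors of length at most $H$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being clear. Put $Y=H^d/\det\Lambda$. We may assume that $\lambda_d\leq H$. The first $d-1$ vectors of a basis span the kernel of a primitive $v\in\Lambda^*$. This kernel has determinant $|v|\det\Lambda$, and $x=H|v|$ satisfies $1\leq x\ll Y$. Given $v$, there are $O((Y/x)^{d-2+\eps})$ choices for these vectors and $O(Y/x)$ for the last one. The number of $v$ with $H|v|\leq x$ is $\ll\prod(1+x\lambda_i/H)\ll x^{d-1}+x^d/Y\ll x^{d-1}$. Now sum dyadically over $x$.
\end{proof}

We call $Z\in\Z^{d\times(d-a)}$ \emph{primitive} if its columns extend to a basis of $\Z^d$. Let $\Pi(Z)$ be the lattice of integer vectors orthogonal to these columns. It has the same determinant as the lattice spanned by the columns, and the orthogonal projection of $\Z^d$ to its span is $\Pi(Z)^*$. Let $P(Z)\in\Z^{a\times d}$ have as its rows a reduced basis of $\Pi(Z)$, oriented so that
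\begin{equation}\label{2.3}
\det(X|Z)=\det(P(Z)X)\qquad(X\in\Z^{d\times a}).
\end{equation}

\begin{lemma}\label{lem2.2}
Let $a\geq2$, $0\leq s<d-a$ and $\Xi>0$. The number of $(X|Z)\in\SL_d(\Z)$ of length at most $H$, where $X$ has $a$ columns, the last $s$ columns of $Z$ are prescribed, and $\lambda_1(\Pi(Z))\leq H^{d/a-1}/\Xi$, is
\[ \ll H^{d(d-s)-d+(a+1)s+\eps}\,\Xi^{-1}. \]
Without the condition on $\lambda_1$, the same bound holds with $\Xi=1$.
\end{lemma}

\begin{proof}
Put $d'=d-s$. Let the prescribed columns span a lattice $V$ of determinant $v\geq1$. Suppose that the minima of $\Pi=\Pi(Z)$ have dyadic sizes $R_1,\dots,R_a$, and put $D=R_1\cdots R_a\ll H^{d-a}$. A reduced basis of $\Pi$ consists of integer vectors in the $d'$-dimensional space $V^\perp$, and we may assume that $|b_a\cdot b_1|\leq|b_1|^2$. So there are $O(D^{d'}R_1/R_a)$ choices for $\Pi$.

Put $Y=H^{d'-a}v/D$. By Lemma \ref{lem2.1}, there are $O(Y^{d'-a-1+\eps})$ choices for the free columns of $Z$ modulo $V$, and $O((H^aD)^{a-1+\eps})$ choices for the projection of $X$ to $\Pi^*$. Each column of $X$ then has $O(Y)$ possible values modulo $V$. Finally, each class modulo $V$ has $O(H^s/v)$ representatives of length at most $H$. The product of these bounds is
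\[ \ll H^{sd'+(d'-a)(d'-1)+a(a-1)+\eps}D^aR_1/R_a. \]
Since $R_a\geq D^{1/a}$, we have $D^aR_1/R_a\ll H^{a(d-a)}/\Xi$, and the first claim follows. The second holds because $\lambda_1(\Pi)\ll H^{d/a-1}$ in all cases.
\end{proof}

We also need the delta method of Duke--Friedlander--Iwaniec \cite{DFI} and Heath-Brown \cite{HB}, in the form given by Marmon--Vishe \cite[Proposition 1.2]{MV}.

\begin{lemma}\label{lem2.3}
Let $Q\geq1$. There are functions $p_q(z)\ll1$ such that, for all $m\in\Z$ and $A>0$,
\[ \1_{m=0}=\sum_{q\leq Q}\ \sum_{a\in(\Z/q\Z)^\times}\int_{|z|<(qQ)^{-1+\eps}}p_q(z)e((a/q+z)m)\d z+O_{A,\eps}(Q^{-A}). \]
\end{lemma}

\section{The quadratic determinant equation}\label{sec3}

Let $\Pi$ be a lattice in an oriented Euclidean plane, with determinant $D$ and minima $1\leq\lambda_1\leq\lambda_2$. We regard pairs of vectors in the plane as $2\times2$ matrices, and we put $\cV=\{U\in(\Pi^*)^2:D\det U=1\}$. For $1\leq K\leq N$ and $|U_0|\ll N$, consider
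\[ S(\Theta)=\sum_{U\in\cV}w((U-U_0)/K)e(\Theta\cdot U). \]
We detect the equation by Lemma \ref{lem2.3} with $Q=N\sqrt D$, substitute $y=Dz$, and apply Poisson summation in residue classes modulo $q$. The complete sum over $a$ and $U$ is $q^2$ times a Kloosterman sum with one argument equal to $-1$. By Weil's bound it is $O(q^{5/2+\eps})$. Write $\det U=\frac12U\cdot JU$, so that $J$ is symmetric and orthogonal. The oscillatory integral is Gaussian, and its absolute value at the frequency $\beta$ is
\[ I(y,\beta)=\frac{K^4}{1+y^2K^4}\exp\Big(-\frac{\pi K^2|\beta+yJU_0|^2}{1+y^2K^4}\Big). \]
Therefore
\begin{equation}\label{3.1}
S(\Theta)\ll1+DQ^\eps\sum_{q\leq Q}q^{-3/2}\int_{|y|\leq DQ^\eps/(qQ)}\ \sum_{b\in\Pi^2}I(y,\Theta-b/q)\d y.
\end{equation}
In this range $q(1+|y|K^2)/K\ll Q^\eps\sqrt DN/K$. The sum over $b$ of the exponential factor is therefore $\ll Q^{4\eps}(N/K)^4(\lambda_2/\lambda_1)^2$. It follows that the terms with $\max(q,|y|K^2)\geq L\geq1$ contribute
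\begin{equation}\label{3.2}
\ll Q^\eps DK^2(N/K)^4(\lambda_2/\lambda_1)^2L^{-1/2}.
\end{equation}

We draw a global and a local consequence. Let $F_H(U)=\1_{\det U=1}w(U/H)$ for $U\in\Z^{2\times2}$. Let $\fM_H(L)$ be the set of $\alpha\in(\R/\Z)^{2\times2}$ lying within $L/H$ of a point $b/q$ with $q\leq L$. This set has measure $O(L^9H^{-4})$.

\begin{lemma}\label{lem3.1}
Let $H,L\geq1$ and $p\geq20$. Then $\hat F_H\ll H^{2+\eps}$ everywhere, and $\hat F_H\ll H^{2+\eps}L^{-1/2}$ outside $\fM_H(L)$. Moreover,
\[ \int|\hat F_H|^p\ll H^{2p-4+\eps}\quad\text{and}\quad\int_{\alpha\notin\fM_H(L)}|\hat F_H|^p\ll H^{2p-4+\eps}L^{-1}. \]
\end{lemma}

\begin{proof}
Take $\Pi=\Z^2$, $U_0=0$ and $K=N=H$. The first bound is \eqref{3.2} with $L=1$. Outside $\fM_H(L)$, the terms of \eqref{3.1} with $\max(q,|y|H^2)<LH^{-\eps}$ are smaller than any power of $H$, which gives the second bound. For the integrals, sum over the sets $\fM_H(2L')\setminus\fM_H(L')$ with $L'\leq H$ dyadic, and note that $9-p/2\leq-1$.
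\end{proof}

Define the \emph{height} of $\Theta$ by
\[ \hgt(\Theta)=\min\{q+|q\Theta-b|:q\geq1,\ b\in\Pi^2\}, \]
and similarly for a single vector of the plane. The height depends only on $\Theta$ modulo $\Pi^2$. It satisfies $\hgt(\Theta-\Theta')\leq\hgt(\Theta)\hgt(\Theta')$ and $\hgt(\Theta)\leq1+|\Theta|$.

\begin{lemma}\label{lem3.2}
If $K\asymp N^{1/2}$ and $N^{n/2-C}\leq\lambda_1\leq\lambda_2\leq N^{n/2+C}$, then
\[ S(\Theta)\lesssim\frac{DK^3}{(K+|U_0|)\hgt(\Theta)}+DN^{-10}. \]
\end{lemma}

\begin{proof}
By \eqref{3.2} we may restrict \eqref{3.1} to $q,|y|K^2\leq N^C$. The function $I(y,\beta)$ is negligible unless
\begin{equation}\label{3.3}
|\beta+yJU_0|\lesssim Y/K,\qquad\text{where }Y=1+|y|K^2.
\end{equation}
As $|U_0|\ll K^2$, this forces $1+|\beta|\lesssim Y\leq N^C$. Distinct points $b/q$ are at least $\lambda_1N^{-C}$ apart. Since $n$ is large, only one such point $b_0/q_0$, written in lowest terms, can contribute. The sum over the multiples $q$ of $q_0$ gives $O(q_0^{-3/2})$.

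For $Y$ in a dyadic range, we have $I\ll K^4/Y^2$, and the $y$ satisfying \eqref{3.3} have measure $\lesssim Y/(K(K+|U_0|))$. Hence
\[ \int I(y,\beta)\d y\lesssim\frac{K^3}{(K+|U_0|)(1+|\beta|)}. \]
It remains to note that $q_0(1+|\Theta-b_0/q_0|)\geq\hgt(\Theta)$.
\end{proof}

Our last estimate in this section is the energy bound needed for the minor arcs. What matters is that the loss $H^{3sr}$ does not involve $k$.

\begin{lemma}\label{lem3.3}
Let $s\leq k-3$, and let $V\in\Z^{k\times s}$ satisfy $|V|\leq H$. Let $f$ be the indicator function of the set of $A\in\Z^{k\times(k-s)}$ with $|A|\leq H$ and $\det(A|V)=1$. Then, writing $\mathcal H=H^{k(k-s)}$, we have
\[ \|\hat f\|_r^r\ll\mathcal H^{r-1}H^{-kr+3sr+\eps}. \]
\end{lemma}

\begin{proof}
Write $(A|V)=(X|B)$, where $X$ has two columns. Split $f$ into $O(\log 2H)$ pieces $f_\Xi$, on which $\lambda_1(\Pi(B))\asymp H^{k/2-1}/\Xi$ for some dyadic $\Xi\gg1$. By Lemma \ref{lem2.2},
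\[ \|\hat f_\Xi\|_\infty\ll\mathcal HH^{-k+3s+\eps}\,\Xi^{-1}. \]
Fix $B$ occurring in this piece. Then $\det\Pi(B)\gg H^{k-2}\Xi^{-2}$ and $\lambda_2(\Pi(B))\ll\Xi H^{k/2-1}$. Thus the linear map $X\mapsto P(B)X$ sends the relevant $X$ to elements of $\SL_2(\Z)$ of length $O(\Xi H^{k/2})$, and it takes each value $O(\Xi^4)$ times. Counting solutions of the additive equation in \eqref{2.1} with $p=20$, and using Lemma \ref{lem3.1} and \eqref{2.2}, we obtain
\[ \|\hat f_\Xi\|_{20}^{20}\ll(\mathcal HH^{-2k})^{19}\,\Xi^{76}(\Xi H^{k/2})^{36}H^\eps=\mathcal H^{19}H^{-20k+\eps}\,\Xi^{112}. \]
As $r-20=112$, the lemma follows from $\|\hat f_\Xi\|_r^r\leq\|\hat f_\Xi\|_\infty^{r-20}\|\hat f_\Xi\|_{20}^{20}$.
\end{proof}

\section{The real density}\label{sec4}

For $j\in\{0,1\}$, let $\mu_j$ be the limit of the measures $(2\eta)^{-1}\1_{|\det M-j|<\eta}\d M$. Both are invariant under left and right multiplication by $G$. The measure $\mu_0$ is homogeneous of degree $\Delta$, and $\mu_1$ is the Haar measure for which $\Gamma\backslash G$ has volume $\zeta(2)\cdots\zeta(n)$, see \cite{Si}. In terms of the singular values $s_1\geq\dots\geq s_n$, the measure $\mu_j$ is a fixed Haar measure on $\mathrm{SO}(n)^2$ times
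\[ \prod_{i<l}(s_i^2-s_l^2)\frac{\d s_1\cdots\d s_{n-1}}{s_1\cdots s_{n-1}},\qquad s_n=\frac j{s_1\cdots s_{n-1}}. \]
It follows that
\begin{equation}\label{4.1}
\mu_j\{M:|M|\ll N,\ s_{n-1}\leq S\}\ll N^{\Delta-2}S^2.
\end{equation}
For $M\in G$ with $s_{n-1}\geq N^{1/2}$, let $M^\circ$ be obtained by replacing $s_n$ with $0$. Then $|M-M^\circ|\leq1$, and $M\mapsto M^\circ$ carries $\mu_1$ to $(1+O(1/N))\mu_0$ on this region. Hence
\begin{equation}\label{4.2}
\mu_1\{\|M\|\leq N\}=\sigma_\infty N^\Delta+O(N^{\Delta-1}).
\end{equation}

We next introduce the functions which will replace the ball. Fix a Schwartz function $\phi\geq0$ on $\R$ with integral $1$ whose Fourier transform is supported in $[-1,1]$. For $t\asymp N$, put $\psi_t=\1_{[-N^2,t]}*\phi$. Then
\begin{equation}\label{4.3}
\psi_t(x)=\int_{-1}^1c_t(\tau)e(\tau x)\d\tau,\qquad c_t(\tau)\ll\min(N^2,|\tau|^{-1}).
\end{equation}
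A \emph{weight} for the norm $\|\cdot\|$ is a function of the form
\begin{equation}\label{4.4}
W(M)=\int K^{-n^2}w((M-M_0)/K)\,\psi_t(\ell(M))\d\lambda(M_0,\ell,t).
\end{equation}
Here $K\asymp N^{1/2}$, and $\lambda$ is a positive measure whose projection to the variable $M_0$ is at most Lebesgue measure. We require, for some $\rho\asymp N^{1/2+\eps}$, that $\lambda$ is supported on triples in which $\|M_0\|\leq N+\rho$, $|t-N|\leq\rho$, and $\ell$ is a linear form with $\ell\leq\|\cdot\|$. Note that $0\leq W\leq1$, and that $W$ is negligible outside a ball $|M|\ll N$.

\begin{lemma}\label{lem4.1}
There are weights $W^\pm$ such that $W^-\leq\1_{\|M\|\leq N}\leq W^+$ on $G$, up to negligible errors, and
\[ \int W^\pm\d\mu_1-\sigma_\infty N^\Delta\lesssim N^{\Delta-1}. \]
\end{lemma}

\begin{proof}
Put $K=N^{1/2}$ and $\rho_0=N^{1/2+\eps}$, and let $\rho$ be a large multiple of $\rho_0$. For each $M_0$ choose, measurably, a nearest singular matrix $M_1$ and a linear form $\ell\leq\|\cdot\|$ with $\ell(M_1)=\|M_1\|$. Put
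\[ d(M_0)=\sup\{\|M\|-\ell(M):M\in G,\ |M-M_0|\leq\rho_0\}, \]
or $d(M_0)=0$ if there is no such $M$. Every point of $G$ lies within $1$ of a singular matrix, so $d(M_0)\ll\rho_0$. Define $W^\pm$ by integrating over $\|M_0\|\leq N+\rho$ with this choice of $\ell$, taking $t=N+N^\eps$ for $W^+$ and $t=N-N^\eps-d(M_0)$ for $W^-$. The required inequalities hold by construction. Moreover, on $G$ both weights agree with $\1_{\|M\|\leq N}$ up to a negligible error unless
\begin{equation}\label{4.5}
\big|\|M\|-N\big|\leq2N^\eps+d^*(M),\qquad d^*(M)=\sup_{|M_0-M|\leq\rho_0}d(M_0).
\end{equation}
By \eqref{4.1} and \eqref{4.2}, it suffices to show that the $M$ satisfying \eqref{4.5} and $s_{n-1}\asymp S$ have measure $\lesssim N^{\Delta-1}$, for each dyadic $S\geq N^\eps\rho_0$.

Choose a basis of the trace zero matrices consisting of matrices $E$ with $E^2=0$, and let $\mathcal D$ run over the maps $A\mapsto EA$ and $A\mapsto AE$. Let $\eta$ be a large multiple of $\rho_0/S$, and put
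\[ \omega(A)=\sum_{\mathcal D}\big(\|A+\eta\mathcal DA\|+\|A-\eta\mathcal DA\|-2\|A\|\big). \]
We claim that, with $A=M^\circ$,
\begin{equation}\label{4.6}
d^*(M)\ll\omega(A)+\eta^2N.
\end{equation}
Let $\mathcal C$ be the convex hull of the points $\pm\eta\mathcal DA$. Every matrix of determinant $0$ or $1$ within $4\rho_0$ of $A$ lies within $O(\eta^2N)$ of $A+\frac13\mathcal C$. Indeed, take orthonormal coordinates in which $A$ is diagonal. The $(n,n)$ entry of such a matrix is $O(1+\rho_0^2/S)$, by the Schur complement formula. Its other entries are matched by a matrix $A+EA+AE'$, with $E,E'$ of trace zero and size $O(\rho_0/S)$.

By convexity, $\|\cdot\|$ exceeds a supporting form at $A$ by at most $\omega(A)$ on $A+\mathcal C$. Now let $|M_0-M|\leq\rho_0$, and let $M'\in G$ satisfy $|M'-M_0|\leq\rho_0$. Approximate $M_1$ and $M'$ as above by $A_1,A'\in A+\frac13\mathcal C$. Then $A''=2A_1-A'\in A+\mathcal C$, and
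\[ \|A'\|-\ell(A')\leq\|A'\|+\|A''\|-2\ell(A_1)=\|A'\|+\|A''\|-2\|A_1\|+O(\eta^2N). \]
The right-hand side is at most $2\omega(A)+O(\eta^2N)$, which proves \eqref{4.6}.

Let $\mathcal R$ be the set of singular $A$ with $|A|\asymp N$ and $s_{n-1}\asymp S$. Since $\omega$ and $\mu_0$ are homogeneous, polar coordinates bound the measure that we seek by
\[ \ll N^{-1}\int_{\mathcal R}(N^\eps+\eta^2N+\omega)\d\mu_0. \]
The flow $A\mapsto A+u\mathcal DA$ preserves $\mu_0$, and for $|u|\leq1$ it changes singular values by bounded factors. Along each orbit the norm is convex and $O(N)$-Lipschitz, so its second difference of step $\eta$ has average $O(\eta^2N)$ over $|u|\leq1$. Hence \eqref{4.1} gives $\int_{\mathcal R}\omega\d\mu_0\ll\eta^2N^{\Delta-1}S^2$. The measure in question is thus $\ll N^{\Delta-1+\eps}+\rho_0^2N^{\Delta-2}$, as required.
\end{proof}

\section{Major arc analysis}\label{sec5}

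Write $M=(X|Z)$, where $X$ has two columns. Given a weight $W$, put
\[ \cN(W)=\sum_{M\in\Gamma}W(M)\quad\text{and}\quad\cZ(W)=\int_{[0,1]^{(n-2)\times2}}\ \sum_{(X|Z)\in\Gamma}W(X+Zy\,|\,Z)\d y. \]
This section and the next are devoted to the following result.

\begin{proposition}\label{prop5.1}
For every weight $W$, we have $\cN(W)-\cZ(W)\lesssim N^{\Delta-1}$.
\end{proposition}

\subsection{The decomposition}
We may assume that $Z$ is primitive and $|Z|\ll N$. Write $Z=(Y|Z_*)$, where $Y$ has $k-2$ columns, and put
\[ P=P(Z_*),\qquad B=PY,\qquad p=P(B). \]
The rows of $pP$ form a basis of $\Pi(Z)$, and $\det M=\det(pPX)$ by \eqref{2.3}. Let $\chi$ be the indicator function of the primitive $B\in\Z^{k\times(k-2)}$ with
\[ N^{n/2-n/k-k-1}\leq\lambda_1(\Pi(B))\leq\lambda_2(\Pi(B))\leq N^{n/2-n/k+3}. \]
We call $Z$ \emph{regular} if $\lambda_1(\Pi(Z_*))\geq N^{n/k-2}$ and $\chi(B)=1$.

As $\det\Pi(Z_*)\ll N^{n-k}$, the first condition implies that $\lambda_k(\Pi(Z_*))\ll N^{n/k+k-2}$. If in addition $\lambda_1(\Pi(Z))\geq N^{n/2-2}$, then $\lambda_2(\Pi(Z))\ll N^{n/2}$, and so $\chi(B)=1$. Lemma \ref{lem2.2} with $a\in\{2,k\}$, $s=0$ and $\Xi\asymp N$ now shows that irregular $Z$ contribute $\lesssim N^{\Delta-1}$ to both $\cN(W)$ and $\cZ(W)$. For regular $Z$ we have
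\[ N^{n/2-k-3}\ll\lambda_1(\Pi(Z))\leq\lambda_2(\Pi(Z))\ll|pP|\ll N^{n/2+k+1}. \]

Put $H_2=N^{n/2+k+12}$ and $Q_0=N^{C_1}$, where $C_1$ is a large absolute constant. Split $F=F_{H_2}$ as $F^\sharp+F^\flat$, where $\hat F^\sharp$ is the restriction of $\hat F$ to $\fM_{H_2}(Q_0)$. Both parts are real, and Lemma \ref{lem3.1} gives
\begin{equation}\label{5.1}
F^\sharp(U)\lesssim Q_0^9H_2^{-2}\leq N^{C-n}.
\end{equation}
Since $w(pPX/H_2)=1+O(N^{-20})$ for $|X|\ll N$, we have $\cN(W)-\cN^\sharp-\cN^\flat\lesssim N^{\Delta-1}$, where
\[ \cN^\sharp=\sum_{Z\ \text{regular}}\ \sum_{X\in\Z^{n\times2}}W(X|Z)F^\sharp(pPX) \]
and $\cN^\flat$ is defined likewise. Proposition \ref{prop5.1} will follow from Lemmas \ref{lem5.3} and \ref{lem6.3} below.

\subsection{Spacing of the frequencies}
Let $Z$ be regular, and write $\Pi=\Pi(Z)$ and $D=\det\Pi$. Let $\pi$ be the orthogonal projection onto the column space of $Z$, and put $x^\perp=x-\pi x$. We apply these maps to matrices column by column. The quantity
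\[ \fm(Z)=N^{2n-2}/D\gg N^n \]
is the expected number of completions $X$. Let $\delta_Z(L)$ be the minimum of $1$ and of the numbers $|\pi m|$, where $m\in\Z^n\setminus\Pi$ and $\hgt(m^\perp)\leq L$. Any such $m$ has a non-zero integral inner product with a column of $Z$, so $\delta_Z(L)\gg1/N$.

\begin{lemma}\label{lem5.2}
Let $1\leq L\leq N^C$ and $1/N\ll\delta<1$. Summing over regular $Z$, we have
\[ \sum_{\delta_Z(L)\leq\delta}\fm(Z)\lesssim N^\Delta L^3\delta^{n-2}\quad\text{and}\quad\sum_Z\fm(Z)\delta_Z(L)^{-2}\lesssim N^\Delta L^{6/(n-2)}. \]
\end{lemma}

\begin{proof}
Let $\Pi$ have a reduced basis $p_1,p_2$ of dyadic lengths $R_1,R_2$, so that $D\asymp R_1R_2$. There are $O(D^n)$ such bases. By Lemma \ref{lem2.1}, the sum of $\fm(Z)$ over the $Z$ belonging to one basis is
\[ \lesssim(N^{n-2}/D)^{n-3}N^{2n-2}/D\ll N^\Delta D^{-n}. \]
In particular, $\sum_Z\fm(Z)\lesssim N^\Delta$.

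Suppose that $\delta_Z(L)\leq\delta$. Take $m$ attaining this minimum, and take $q\leq L$ and $b=b_1p_1+b_2p_2$ attaining $\hgt(m^\perp)$. Then $(b_1,b_2,q)=1$. The vector $m_0=qm-b$ satisfies
\[ 0<|m_0|\leq2L,\qquad|\pi m_0|\leq q\delta,\qquad b_1p_1+b_2p_2\equiv-m_0\pmod q. \]
Fix $q$, $m_0$ and the classes of $b_1,b_2$ modulo $q$. The congruence has density $q^{-n}$. The second condition says that $m_0$ makes an angle $O(\vartheta)$ with the span of $p_1,p_2$, where $\vartheta=q\delta/|m_0|$. By rotation invariance, this confines $(p_1,p_2)$ to a set of volume $O(\vartheta^{n-2}D^n)$. Moving $p_1,p_2$ by $O(q)$ turns their span by $O(q/R_1)$, which is less than $\vartheta$. Dividing into cubes of side $q$, we find $O(q^{-n}\vartheta^{n-2}D^n)$ bases. The total number of bases is therefore
\[ \ll D^n\delta^{n-2}\sum_{q\leq L}\ \sum_{0<|m_0|\leq2L}|m_0|^{2-n}\ll D^nL^3\delta^{n-2}. \]
This proves the first bound. The second follows by summing dyadically over $\delta<L^{-3/(n-2)}$.
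\end{proof}

\subsection{The contribution of the major arcs}

\begin{lemma}\label{lem5.3}
We have $\cN^\sharp-\cZ(W)\lesssim N^{\Delta-1}$.
\end{lemma}

\begin{proof}
By \eqref{5.1} and Lemma \ref{lem2.1}, each regular $Z$ contributes $\lesssim N^C\fm(Z)$ to either term. As $n$ is large, Lemma \ref{lem5.2} allows us to assume that
\begin{equation}\label{5.2}
\delta_Z(Q_0^7)\geq N^{-1/4}.
\end{equation}
Fix such a $Z$ and a triple $(M_0,\ell,t)$ in \eqref{4.4}. Write $M_0=(X_0|Z_0)$ and $U_0=X_0^\perp$. The matrix $pPX$ gives the coordinates of $X^\perp\in(\Pi^*)^2$, so we may view $F$, $F^\sharp$ and $F^\flat$ as functions on $(\Pi^*)^2$. Let $S(\Theta)$ be as in \S\ref{sec3}, and let $S^\sharp(\Theta)$ be the same sum with $F^\sharp$ in place of the indicator function of $\cV$.

The Fourier transform of $w((U-U_0)/K)$ on $(\Pi^*)^2$ has $L^1$ norm at most $1$. Thus Lemma \ref{lem3.1} bounds the corresponding sum for $F^\flat$ by $O(H_2^{2+\eps}Q_0^{-1/2})$. Replacing $F$ by $\1_\cV$ costs $\lesssim DN^{-18}$, by Lemma \ref{lem2.1}. For large $C_1$ we obtain
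\begin{equation}\label{5.3}
S^\sharp(\Theta)=S(\Theta)+O(DN^{-10}).
\end{equation}
The same Fourier transform is negligible at distance $\geq1$ from $\Pi^2$. Hence $S^\sharp(\Theta)$ is negligible unless $\hgt(\Theta)\ll Q_0^2$.

The lattice spanned by the columns of $Z$ has dual $\pi(\Z^n)$. For integral $m$ and $X$ we have $e(\pi m\cdot X)=e(-m^\perp\cdot X^\perp)$. Poisson summation with $X^\perp$ fixed therefore gives
\begin{multline}\label{5.4}
\sum_XF^\sharp(pPX)w((X-X_0)/K)e(\theta\cdot X)\\
=\frac{K^{2n-4}}{D^2}\sum_{m\in\Z^{n\times2}/\Pi^2}w(K\pi(\theta-m))\,e(\pi(\theta-m)\cdot X_0)\,S^\sharp((\theta-m)^\perp).
\end{multline}
We only use this with $|\theta|\ll1$, so we may restrict to $\hgt(m^\perp)\leq Q_0^3$. By \eqref{5.2}, the corresponding points $\pi m$ are $N^{-1/4}$-separated, and at most one of them matters for each $\theta$.

Write $\ell(X|0)=\xi\cdot X$, so that $|\xi|\ll1$. We expand $\psi_t$ by \eqref{4.3} and apply \eqref{5.4} with $\theta=\tau\xi$. After integration over $\tau$ and $\lambda$, the terms $DN^{-10}$ in \eqref{5.3} and in Lemma \ref{lem3.2} contribute $\lesssim\fm(Z)/N$. With $S$ in place of $S^\sharp$, the term $m=0$ gives exactly the contribution of $Z$ to $\cZ(W)$. If $\ell(M_0)$ is less than $N$ by a large multiple of $\rho$, we instead replace $\psi_t$ by $1$, at negligible cost, and take $\theta=0$. In that case only $m=0$ contributes.

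It remains to bound the terms with $m\neq0$ and $\ell(M_0)\geq N-O(\rho)$. Consider those with $L/2<\hgt(m^\perp)\leq L$, and put $\delta=\delta_Z(L^2)\geq N^{-1/4}$. The points $\pi m$ are at least $\delta$ from each other and from $0$. Only those within $N^\eps/K$ of the segment $[-1,1]\pi\xi$ matter. Thus we may assume that $|\pi\xi|\gg\delta$, and we have
\[ \sum_m\int_{-1}^1|c_t(\tau)|w(K\pi(\tau\xi-m))\d\tau\lesssim\sum_m\frac1{K|\pi m|}\lesssim\frac1{K\delta}. \]

We now integrate over $M_0$. The Gaussian in $Z_0$ gives $K^{n(n-2)}$. Moving $X_0$ by a large multiple of $\rho/\delta$ in the direction $\pi\xi$ raises $\ell(M_0)$ above $N+\rho$. So, for fixed $Z_0$ and $U_0$, the point $\pi X_0$ lies in a convex section of $\{\|M_0\|\leq N+\rho\}$, within $O(\rho/\delta)$ of its boundary. Such points have volume $\lesssim N^{2n-5}K/\delta$. Finally, $S$ is negligible unless $U_0$ is within $\rho$ of $\cV$, in which case $\det U_0\ll\rho(\rho+|U_0|)$. The integral of $(K+|U_0|)^{-1}$ over such $U_0$ with $|U_0|\ll N$ is $\lesssim N^2K$. By Lemma \ref{lem3.2}, the terms under consideration contribute
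\[ \lesssim K^{-n^2}\cdot K^{n(n-2)}\cdot\frac{N^{2n-5}K}\delta\cdot N^2K\cdot\frac{K^{2n-4}}{D^2}\cdot\frac{DK^3}L\cdot\frac1{K\delta}=\frac{\fm(Z)}{NL\delta^2}. \]
By Lemma \ref{lem5.2}, the sum of this over $Z$ is $\lesssim N^{\Delta-1}L^{-1+12/(n-2)}$. Summing over dyadic $L$ completes the proof.
\end{proof}

\section{Minor arc analysis}\label{sec6}

Put $H_1=N^{n/k+k}$ and $\nu=k(r-1)$. Let $v$ be a fixed smooth, compactly supported real function which equals $1$ on the unit ball. For $A\in\Z^{k\times2}$ and $B\in\Z^{k\times(k-2)}$, define
\[ g(A|B)=N^n\chi(B)\1_{|B|\leq H_1}v(A/H_1)F^\flat(P(B)A). \]
This is a single function on $\Z^{k\times k}$, independent of $Z_*$. In this section, $\sum^*$ always refers to $r$ variables.

\begin{lemma}\label{lem6.1}
We have $\|\hat g\|_r^r\lesssim N^CH_1^{k\nu}Q_0^{-1}$, where $C$ does not depend on $C_1$.
\end{lemma}

\begin{proof}
Fix $B$ with $\chi(B)=1$ and $|B|\leq H_1$, and put $p=P(B)$. The Fourier transform $\kappa$ of $w(A/H_1)$ is non-negative and has integral $1$. The transform of $w(A/H_1)F^\flat(pA)$ is $\int\hat F^\flat(\alpha)\kappa(\theta-p^T\alpha)\d\alpha$, and
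\[ \int\kappa(\theta-p^T\alpha)\d\alpha\leq\sum_{pA=0}w(A/H_1)\ll\big(H_1^{k-2}/\det\Pi(B)\big)^2\leq N^C. \]
By H\"older's inequality and Lemma \ref{lem3.1}, the $r$-th moment of this transform is
\[ \ll N^C\|\hat F^\flat\|_r^r\lesssim N^CH_2^{2r-4}Q_0^{-1}\leq N^{C-nr}H_1^{2k(r-1)}Q_0^{-1}. \]
The transform of $(v/w)(A/H_1)$ has $L^1$ norm $O(1)$, so the same bound holds with $v$ in place of $w$. Now apply \eqref{2.2}, noting that $B$ takes $O(H_1^{k(k-2)})$ values.
\end{proof}

By \eqref{5.1}, we also have $g(A)\lesssim N^Cf(A)$ on $\Z^{k\times k}$, where $f(A)=1+H_1^k\1_{\det A=1}$. We use this majorant for tuples which satisfy extra linear relations.

\begin{lemma}\label{lem6.2}
Let $\cK\subseteq\Q^\nu$ be a subspace of dimension $j\geq1$, spanned by integer vectors of length $O(N^C)$. Then
\[ \sideset{}{^*}\sum f(A_1)\cdots f(A_r)\lesssim N^CH_1^{k(\nu-j)+kj/2-1}, \]
where the sum is over $A_l\in\Z^{k\times k}$ with $|A_l|\leq H_1$ such that $(A_1|\cdots|A_{r-1})$ annihilates $\cK$.
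\end{lemma}

\begin{proof}
We view a vector of $\cK$ as $r-1$ blocks in $\Q^k$. If a subspace $\Sigma\subseteq\Q^k$ of dimension $s$ is spanned by integer vectors of length $O(N^C)$, then there is $T\in\SL_k(\Z)$ with $|T|\ll N^C$ whose last $s$ columns span $\Sigma$. Replacing $A_l$ by $A_lT$ preserves $f$, and enlarges the range by a factor $O(N^C)$.

Suppose first that $j\geq3$. Consider the vectors of $\cK$ supported on the first $l$ blocks, and let $\Sigma_l$ be the space of their $l$-th blocks. The dimensions $s_l$ of these spaces sum to $j$. Once $A_1,\dots,A_{l-1}$ are chosen, $A_l$ is prescribed on $\Sigma_l$. After the substitution above, Lemma \ref{lem2.2} with $a=2$ gives
\[ \sum_{A_l}f(A_l)\lesssim N^CH_1^{k(k-s_l)+3s_l} \]
for $s_l\leq k-3$, and for larger $s_l$ this bound is trivial. The last matrix $A_r$ is determined by the others, and $f(A_r)\ll H_1^k$. The whole sum is thus $\lesssim N^CH_1^{k(\nu-j)+3j+k}$. This suffices, since $3j+k\leq kj/2-1$.

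Now suppose that $j\leq2$. Let $\Sigma$ be spanned by all blocks of all vectors of $\cK$, so that its dimension $s$ is at most $2r$. Write $A_lT=(A_l'|V_l)$, where $V_l$ has $s$ columns. The relations imposed by $\cK$ involve only the $V_l$, and they leave $O(N^CH_1^{k(s(r-1)-j)})$ choices for $V_1,\dots,V_r$. For each choice, \eqref{2.1} and Lemma \ref{lem3.3} show that the sum over the $A_l'$ is $\lesssim N^CH_1^{k(k-s)(r-1)+3sr}$. The whole sum is thus $\lesssim N^CH_1^{k(\nu-j)+6r^2}$. This suffices, since $6r^2\leq k/2-1$.
\end{proof}

\begin{lemma}\label{lem6.3}
If $C_1$ is sufficiently large, then $\cN^\flat\lesssim N^{\Delta-1}$.
\end{lemma}

\begin{proof}
In this proof, $X$ and $X_0$ denote the first $k$ columns of $M$ and $M_0$. For $P\in\Z^{k\times n}$, put
\[ \Phi(P,X_0)=\sup_\theta\Big|K^{-nk}\sum_{X\in\Z^{n\times k}}w((X-X_0)/K)g(PX)e(\theta\cdot X)\Big|. \]
We insert \eqref{4.3} and \eqref{4.4}, and integrate over the other columns of $M_0$. Up to a negligible error, this gives
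\[ \cN^\flat\lesssim N^{-n}\sum_{Z_*}\int_{|X_0|\ll N}\Phi(P(Z_*),X_0)\d X_0, \]
where $Z_*$ is primitive, $|Z_*|\ll N$ and $\lambda_1(\Pi(Z_*))\geq N^{n/k-2}$.

Suppose that the rows of $P(Z_*)$ have lengths in $(R_i/2,R_i]$, where $N^{n/k-2}\leq R_i\ll N^{n/k+k-2}$, and put $R=R_1\cdots R_k\ll N^{n-k}$. By Lemma \ref{lem2.1}, each $P$ arises from
\[ \lesssim(N^{n-k}/R)^{n-k-1}\ll N^{n(n-k)}R^{-n} \]
matrices $Z_*$. Let $\mathbb E_P$ denote the average over \emph{all} integer matrices whose $i$-th row lies in $[-R_i,R_i]^n$, and let $\mathbb E_{X_0}$ denote the average over $|X_0|\ll N$. By positivity and H\"older's inequality, it suffices to prove that
\begin{equation}\label{6.1}
\mathbb E_{X_0}\mathbb E_P\,\Phi(P,X_0)^r\lesssim N^{-r}.
\end{equation}

Write $w((X-X_0)/K)=w_1(X)^2$. Then $\|\hat w_1\|_1\leq1$ and $\|\hat w_1\|_\infty\ll K^{nk}$. Expressing the sum in $\Phi$ as a convolution with $\hat w_1$, we obtain
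\[ \Phi(P,X_0)^r\ll K^{-nk(r-1)}\sideset{}{^*}\sum\prod_{l=1}^rw_1(X_l)g(PX_l). \]
Hence, up to a negligible error, the left-hand side of \eqref{6.1} is
\begin{equation}\label{6.2}
\lesssim\mathbb E_{\mathbf X}\Big|\mathbb E_P\prod_{l=1}^rg(PX_l)\Big|.
\end{equation}
Here $\mathbf X=(X_1|\cdots|X_{r-1})\in\Z^{n\times\nu}$, and $X_r$ is determined by the additive relation. The entries of $X_1$ and of the differences $X_l-X_1$ with $2\leq l<r$ are independent, and are uniform in intervals of lengths $\asymp N$ and $\asymp\rho$ respectively.

Suppose that $\mathbf X$ has rank $\nu$. Choose $\nu$ independent rows, and fix the columns of $P$ which correspond to the other rows. Then $P\mapsto P\mathbf X$ is an injective affine map from $\Z^{k\times\nu}$ to itself. Such a map preserves the $L^1$ norm of Fourier transforms, since its transpose preserves the measure on the torus. So the indicator function of the image of our box has a Fourier transform of $L^1$ norm $\lesssim1$. Expanding this function and applying \eqref{2.1} and Lemma \ref{lem6.1}, we get
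\[ \mathbb E_P\prod_{l=1}^rg(PX_l)\lesssim R^{-\nu}\|\hat g\|_r^r\lesssim N^CQ_0^{-1}. \]
This $C$ does not depend on $C_1$. We fix $C_1\geq C+r$, also large enough for \eqref{5.3}.

Now suppose that $\mathbf X$ has rank $\nu-j$ with $j\geq1$. After subtracting $X_1$ from the other blocks, some $j$ columns lie in the span of the remaining ones. The probability of this is
\[ \ll K^{-j(n-\nu)}\ll N^CH_1^{-kj/2}. \]
By Cramer's rule, the kernel $\cK$ of $\mathbf X$ is spanned by integer vectors of length $O(N^C)$. The matrix $P\mathbf X$ annihilates $\cK$, and it takes each value with probability $\ll R^{-(\nu-j)}\leq N^CH_1^{-k(\nu-j)}$. Also $|PX_l|\leq H_1$. By Lemma \ref{lem6.2}, these $\mathbf X$ contribute $\lesssim N^CH_1^{-1}\leq N^{C-n/k}$ to \eqref{6.2}. As $n$ is large, this proves \eqref{6.1}.
\end{proof}

The proof of Proposition \ref{prop5.1} is now complete.

\section{Proof of Theorem \ref{thm1.1} and Corollary \ref{cor1.2}}\label{sec7}

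We first convert Proposition \ref{prop5.1} into almost invariance.

\begin{lemma}\label{lem7.1}
Let $W$ be a weight, let $a,b$ lie in a fixed compact subset of $G$, and put $W_{a,b}(M)=W(aMb)$. Then $\cN(W_{a,b})-\cN(W)\lesssim N^{\Delta-1}$.
\end{lemma}

\begin{proof}
Up to a negligible error, $W_{a,b}$ is a weight for the norm $\|aMb\|$. Indeed, $M\mapsto aMb$ preserves Lebesgue measure. For a small constant $c$, the Gaussian probability density $K^{-n^2}w(aMb/K)$ is the convolution of $(cK)^{-n^2}w(M/cK)$ with another Gaussian probability density of width $O(K)$. We truncate the latter at radius $\rho$ and absorb it into $\lambda$.

The integrand in the definition of $\cZ(W)$ is periodic modulo $1$ in $y$. Hence $\cZ(W)$ does not change when $W$ is composed with a map $(X|Z)\mapsto(X+Zy_0|Z)$. Two applications of Proposition \ref{prop5.1} now prove the lemma for such maps with $y_0\ll1$. Transposition, and right multiplication by signed permutation matrices in $\Gamma$, preserve both $\Gamma$ and the class of weights. So the lemma holds for every operation which adds a bounded multiple of one column or row to another. The map $M\mapsto aMb$ is a composition of $O(1)$ such operations.
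\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Let $W$ be one of the weights $W^\pm$ in Lemma \ref{lem4.1}, and put $\mu=\mu_1/(\zeta(2)\cdots\zeta(n))$. Fix a continuous, compactly supported, right $\mathrm{SO}(n)$-invariant function $\varphi\geq0$ on $G$ with $\int\varphi\d\mu=1$. Put $\Psi(x)=\sum_{\gamma\in\Gamma}\varphi(\gamma x)$. By Lemma \ref{lem7.1} and unfolding, $\cN(W)$ differs by $\lesssim N^{\Delta-1}$ from
\[ \iint\varphi(a)\varphi(b)\sum_{\gamma\in\Gamma}W(a^{-1}\gamma b)\d\mu(a)\d\mu(b)=\int_GW(M)\int_{\Gamma\backslash G}\Psi(x)\Psi(xM)\d\mu(x)\d\mu(M). \]
For $n\geq3$, a matrix coefficient of an $\mathrm{SO}(n)$-fixed unit vector, in a unitary representation of $G$ without invariant vectors, is $O((s_n/s_1)^{1/2-\eps})$ by \cite[Theorem 1.1]{Oh}. We apply this to $\Psi-1$. The inner integral on the right is always $O(1)$, and it is $1+O(1/N)$ when $s_{n-1}\geq N^{1/2}$, since then $s_n/s_1\leq N^{-n/2}$. Using \eqref{4.1} for the remaining $M$, we deduce that
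\[ \cN(W)-\int W\d\mu\lesssim N^{\Delta-1}. \]
The theorem now follows from Lemma \ref{lem4.1}, as $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.2}]
By the Hermite normal form, the integer matrices of determinant $h$ form a disjoint union of $\sum_{d_1\cdots d_n=|h|}d_2d_3^2\cdots d_n^{n-1}$ cosets $\Gamma A$. For each coset, apply Theorem \ref{thm1.1} to the norm $M\mapsto\|MA\|$. A linear change of variables shows that the real density of this norm is $|h|^{1-n}\sigma_\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Af} M. Afifurrahman, \emph{A uniform formula on the number of integer matrices with given determinant and height}, J. Number Theory \textbf{281} (2026), 741--770.

\bibitem{BL} V. Blomer and C. Lutsko, \emph{Hyperbolic lattice point counting in unbounded rank}, arXiv:2309.00522.

\bibitem{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

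\bibitem{CM1} J. Chapman and A. Mudgal, \emph{Counting $2\times2$ integer matrices with a given determinant}, arXiv:2509.20259.

\bibitem{CM2} J. Chapman and A. Mudgal, \emph{Counting solutions to the quadratic determinant equation}, arXiv:2605.15434.

\bibitem{DHP} K. Dhanda, A. Haynes and S. Prasala, \emph{Counting $2\times2$ matrices with fixed determinant and bounded coefficients}, arXiv:2509.16890.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. \textbf{112} (1993), 1--8.

\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. \textbf{71} (1993), 143--179.

\bibitem{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009), 137--212.

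\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993), 181--209.

\bibitem{GN} A. Gorodnik and A. Nevo, \emph{Counting lattice points}, J. Reine Angew. Math. \textbf{663} (2012), 127--176.

\bibitem{GNY} A. Gorodnik, A. Nevo and G. Yehoshua, \emph{Counting lattice points in norm balls on higher rank simple Lie groups}, arXiv:1608.08604.

\bibitem{HB} D. R. Heath-Brown, \emph{A new form of the circle method, and its application to quadratic forms}, J. Reine Angew. Math. \textbf{481} (1996), 149--206.

\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem{Ka} Y. R. Katznelson, \emph{Singular matrices and a uniform bound for congruence groups of $\SL_n(\Z)$}, Duke Math. J. \textbf{69} (1993), 121--136.

\bibitem{MSW} A. Magyar, E. M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. \textbf{155} (2002), 189--208.

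\bibitem{MV} O. Marmon and P. Vishe, \emph{On the Hasse principle for quartic hypersurfaces}, Duke Math. J. \textbf{168} (2019), 2727--2799.

\bibitem{Mau} F. Maucourant, \emph{Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices}, Duke Math. J. \textbf{136} (2007), 357--399.

\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.

\bibitem{Sch} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.

\bibitem{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945), 340--347.

\end{thebibliography}

\end{document}
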